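\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\AF}{\mathcal A_F}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inte}{int}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Anisotropic widths of a surface]{Closed Geodesics Realize the Anisotropic Min-Max Widths of a Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the min-max values of the anisotropic Allen-Cahn energy on a closed surface. For every smooth, even, elliptic integrand and every $p$, we prove that the normalized $p$-th value converges to the anisotropic $p$-width, and that this width is a finite sum of lengths of closed immersed geodesics of the associated reversible Finsler metric. For Riemannian metrics the second assertion is a theorem of Chodosh and Mantoulidis, whose proof depends on the integrability of the sine-Gordon equation. We replace integrability by a topological property of curves in a small convex disc: with the endpoints fixed, families of curves can be contracted without gain of length down to the length of the longest system of chords. A density argument then shows that a min-max limit on which this contraction saves nothing has only straight crossings.
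\end{abstract}

\maketitle

\section{Introduction and Main Results}

Min-max solutions of the anisotropic Allen-Cahn equation concentrate on interfaces that are stationary for a direction-dependent surface energy. On a two-dimensional manifold, stationarity allows networks with junctions at which the arcs do not continue straight. This paper shows that such junctions are never needed to attain the min-max energies.

Let $(M,g)$ be a closed connected Riemannian surface. We fix an integrand $F:TM\to[0,\infty)$, smooth and positive away from the zero section, with
\begin{equation}\label{eq:F}
F(x,\lambda\xi)=|\lambda|F(x,\xi)\quad(\lambda\in\mathbb R),\qquad D^2_{\xi\xi}F^2(x,\xi)>0\quad(\xi\ne0).
\end{equation}
The anisotropic length of a curve $\gamma$ is
\[
\AF(\gamma)=\int_\gamma F(x,\nu_\gamma)\,d\mathcal H^1_g .
\]
This is the length for the reversible Finsler metric $\|\tau\|=F(x,\tau^\perp)$, and every smooth reversible Finsler metric on $M$ arises in this way. The $F$-minimal curves are its geodesics. The corresponding Allen-Cahn energy is
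\[
E_{\eps,F}(u)=\int_M\Big(\frac\eps2F(x,\nabla u)^2+\frac{W(u)}\eps\Big)dV_g,\qquad W(s)=\frac14(1-s^2)^2 .
\]
By Bouchitt\'e \cite{Bou}, it $\Gamma$-converges to $\sigma_W\AF$, where $\sigma_W=\int_{-1}^1\sqrt{2W}$.

In higher dimensions, anisotropic min-max hypersurfaces were constructed by De Philippis and De Rosa \cite{DD} and by De Philippis, De Rosa and Li \cite{DDL}. De Rosa and Pigati \cite{DP} obtained stationary integral varifolds from $E_{\eps,F}$. Multiplicity was studied by Chen and Lan \cite{CL} for strictly stable limit interfaces, and by Jiao and Zou \cite{JZ} for one-parameter min-max. De Rosa and Halavati \cite{DH} proved a Weyl law for the anisotropic widths. They also realized every width by smooth hypersurfaces in dimensions three to six, for integrands close to the area.

Dimension two presents a different difficulty, since min-max curves may cross. For a Riemannian metric, the theory of Pitts \cite{Pitts} and Allard and Almgren \cite{AA} gives geodesic nets. The junctions of these nets have integer density by Aiex \cite{Aiex} and Zhou and Zhu \cite{ZZ}, but this still permits six balanced arcs that do not form three geodesics. Closed geodesics were obtained in the one-parameter case by Calabi and Cao \cite{CC} and Mantoulidis \cite{Man}.

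Chodosh and Mantoulidis \cite{CM} proved that every width of a Riemannian surface is attained by closed geodesics. Further Riemannian results are in \cite{MSS,MSS2,Sun}. The proof in \cite{CM} chooses the potential so that the phase transition equation becomes the elliptic sine-Gordon equation, and then uses the theorem of Liu and Wei \cite{LW}, obtained by inverse scattering, that the ends of its entire solutions of finite index are opposite in pairs. For a general $F$ the equation is quasilinear, and we know of no integrable structure that could play this role.

To state our result we recall the min-max values. A \emph{$p$-parameter space} is a double cover $\tilde X$ of a finite complex $X$ whose class $w\in H^1(X;\mathbb Z_2)$ satisfies $w^p\neq0$. A map on $\tilde X$ is \emph{odd} if the deck transformation changes its sign. Set
\begin{align*}
c_{\eps,p}&=\inf\Big\{\sup_{x}E_{\eps,F}(\Phi(x)):\ \Phi:\tilde X\to H^1(M)\text{ odd and continuous}\Big\},\\
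\omega_p(M,F)&=\inf\Big\{\sup_{x}\AF\big(\partial^*\{\Phi(x)=1\}\big):\ \Phi:\tilde X\to BV(M;\{\pm1\})\\
&\hspace{17em}\text{ odd and $L^1$-continuous}\Big\},
\end{align*}
where $\tilde X$ ranges over all $p$-parameter spaces. The maps in the second line are the lifts of the usual $p$-sweepouts by mod $2$ cycles \cite[Section 5]{MN}, and $0<\omega_p<\infty$ by comparison with the Riemannian case \cite{Guth}. We shall see that requiring continuity in the $BV$ norm does not change $\omega_p$. Hence it agrees with the widths defined in \cite{CM} and \cite{DH}.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected surface and let $F$ satisfy \eqref{eq:F}. For every $p\ge1$ there are primitive closed immersed geodesics $\gamma_1,\dots,\gamma_N$ of the Finsler metric $\|\cdot\|$ and positive integers $m_1,\dots,m_N$ such that
\[
\lim_{\eps\to0}\frac{c_{\eps,p}}{\sigma_W}=\omega_p(M,F)=\sum_{i=1}^Nm_i\,\AF(\gamma_i).
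\]
\end{theorem}

No genericity, curvature condition or closeness to a Riemannian metric is assumed. For $F=|\xi|_g$ the first equality is due to Gaspar and Guaraco \cite{GG} and Dey \cite{Dey}. The second is then \cite[Theorem 1.2]{CM}, of which we obtain a proof without phase transitions. The multiplicities cannot be removed, even for generic Riemannian metrics \cite{MSS}. The theorem concerns the min-max values: we do not claim that the limit interfaces of min-max solutions for the potential $W$ are themselves unions of closed geodesics.

As an application we find all the widths of a class of Finsler spheres.

\begin{corollary}\label{cor:zoll}
Let $F_t$, $t\in[0,1]$, be integrands on $S^2$ that satisfy \eqref{eq:F} and depend continuously on $t$ in $C^0$, with $F_0$ round. Suppose that all geodesics of every $F_t$ are closed, with primitive length $L$. Then $\omega_p(S^2,F_1)=L\lfloor\sqrt p\rfloor$ for every $p$. This applies, with $L=2\int_{S^2}f$, to each Crofton metric
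\[
\AF(\gamma)=\int_{S^2}\#(\gamma\cap\xi^\perp)\,f(\xi)\,d\xi,\qquad f\text{ smooth, positive and even}.
\]
\end{corollary}

The main step is local. Fix $2k$ points on the boundary of a small convex disc. Let $\Lambda$ be the greatest total length of $k$ chords joining them in pairs, and let $S\ge\Lambda$ be the least length of a star joining them to one point. Coning suggests that families of curves with these endpoints can be contracted, without gain of length, down to about the level $S$. Proposition~\ref{prop:straight} says that they can be contracted down to the level $\Lambda$. Thus a balanced junction that is not a crossing of geodesics contributes no topology.

The proof is by induction on $k$. The cases with fewer endpoints, together with a density bound, show that the only possible obstruction above $\Lambda$ lies at the level $S$. When $\Lambda<S$, we move one endpoint until it meets a neighbor, keeping $\Lambda<S$ along the way. The two points then cancel, and contractibility is carried back along the path.

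On the closed surface we apply these contractions in small discs. Either a sweepout can be lowered, or it has a limit whose mass in small balls is no greater than the length of the longest chord system with the same endpoints. Since the number of endpoints is an even integer, this inequality forces the limit to be a union of geodesics near every point.

The tightening in Lemma~\ref{lem:tight} and the selection of annuli in Lemma~\ref{lem:deform} are adapted from Pitts \cite{Pitts}. The threshold $\Lambda$ was suggested by the uncrossing order on matchings in the theory of planar electrical networks \cite{Lam}, although no result of that theory is used.

Section~2 introduces a relaxed space of curves and states the local contraction result. Section~3 proves the density bound, and Section~4 classifies the limits on which contraction saves nothing. Section~5 carries out the induction. Section~6 compares the different min-max values and proves Theorem~\ref{thm:main} and Corollary~\ref{cor:zoll}.

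\section{Preliminaries}

Distances $d$, geodesics and closed balls $B_s(y)$ refer to the Finsler metric. For a $C^1$ vector field $Y$ with flow $\varphi_t$ and a unit vector $\tau$, put
\[
\dv_\tau Y=\frac d{dt}\Big|_{t=0}\|D\varphi_t(\tau)\|.
\]
Given a center $z$, we write $r=d(z,\cdot)$, denote the unit radial field by $\partial_r$, and put $Z_z(x)=r\partial_r=-\exp_x^{-1}(z)$. The directions $\pm\partial_r$ are called \emph{radial}.

We use the following standard facts \cite[Chapters 5 and 6]{BCS}. For small $\rho>0$, geodesics of length at most $10\rho$ are the unique minimizers between their endpoints. In this range $Z_z(x)$ is $C^1$ in $(z,x)$ and smooth for $x\neq z$, and $DZ_z(z)$ is the identity. Also $|dr(\tau)|\le\|\tau\|$, with equality only in radial directions. Rescaled small balls converge smoothly to the unit ball of a strongly convex norm. We may therefore assume that each ball of radius $5\rho$ lies in a chart in which the balls of radius at most $\rho$ that it contains are smooth convex discs.

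\begin{lemma}\label{lem:geom}
If $\rho$ is small, then in $\{0<r<5\rho\}$ the function $r$ is convex along geodesics, strictly so along nonradial ones. Moreover $\dv_\tau\partial_r\ge0$, with equality only for radial $\tau$.
\end{lemma}

\begin{proof}
Fix $x$, let $e=\partial_r(x)$, and for unit $\tau$ put $\alpha_1(\tau)=\dv_\tau\partial_r$ and $\alpha_2(\tau)=(r\circ\gamma_\tau)''(0)$, where $\gamma_\tau$ is the geodesic with velocity $\tau$. Both functions are even. The function $G(\tau)=\|\tau\|-dr(\tau)$ is nonnegative and vanishes on $\partial_r$. The flow $\varphi_t$ of $\partial_r$ preserves $dr$, so
\[
\alpha_1(\tau)=\frac d{dt}\Big|_{t=0}G(D\varphi_t\tau),\qquad \alpha_2(\tau)=-\frac d{dt}\Big|_{t=0}G(\gamma_\tau'(t)).
\]
For each $t$, the two functions of $\tau$ being differentiated have the minimum value zero at $\tau=e$. Hence $\alpha_1$ and $\alpha_2$ vanish at $\pm e$ together with their first derivatives.

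After rescaling by $1/r$, the metric converges smoothly to a norm $N$ as $r\to0$. Thus $r\alpha_1$ and $r\alpha_2$ approach, in $C^2$ and uniformly in $z$ and $e$, the functions
\[
1-\big(DN(\tau)\cdot e\big)\big(DN(e)\cdot\tau\big)\qquad\text{and}\qquad D^2N(e)[\tau,\tau].
\]
By strong convexity these are positive away from $\pm e$ and have nondegenerate minima at $\pm e$. The lemma follows.
\end{proof}

Let $\mathcal D$ be the class of sets with nonempty interior that are finite intersections of balls of radius at most $\rho$. By Lemma~\ref{lem:geom}, each $D\in\mathcal D$ is strictly convex: the open geodesic segment between two of its points lies in $\inte D$.

A \emph{datum} on $D$ is a function $\beta:\partial D\to\{\pm1\}$ with finitely many jumps $q_1,\dots,q_{2k}$. We list them in cyclic order and call them the \emph{ends}. A \emph{matching} is a partition of the ends into pairs, and its length is the sum of the lengths of the $k$ geodesic chords that it determines. Define
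\[
\Lambda(\beta)=\text{greatest length of a matching},\qquad S(\beta)=\min_{y\in D}\sum_{i=1}^{2k}d(y,q_i).
\]
By the triangle inequality $\Lambda\le S$, with equality if and only if the chords of some matching have a common point.

We treat two settings at once. In the \emph{pinned case}, $D\in\mathcal D$ carries a datum $\beta$. In the \emph{closed case}, $D=M$ and there are no ends. In both cases let $\U=\U(D)=\{u\in BV(D):|u|\le1\}$ and define
\begin{gather*}
\mu_u=\tfrac12F(x,Du)\llcorner\inte D+\tfrac12|u-\beta|\,F(x,\nu)\,\mathcal H^1_g\llcorner\partial D,\\
E(u)=\mu_u(D),\qquad I(u)=\int_D(1-u^2)\,dV_g .
\end{gather*}
If $I(u)=0$, then $E(u)$ is the length of a system of curves with the given ends. The advantage of $\U$ is that $\mu_u$ is convex in $u$. Standard facts on traces and slicing of $BV$ functions are taken from \cite{AFP}.

A \emph{varifold} is a finite measure on the bundle of unoriented unit directions $\pm\tau$ over $D$, and its \emph{weight} is its projection to $D$. We fix a metric $\dist$ for weak convergence. The varifold $V_u$ has weight $\mu_u$ and is concentrated on the directions annihilated by $Du$; on $\partial D$ these are the tangent directions.

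Unless stated otherwise, maps into $\U$ are continuous in the $BV$ norm. Weaker continuity is repaired by \emph{affine interpolation}. Let $\Phi$ be $L^1$-continuous on a finite complex, and let $\Phi'$ agree with $\Phi$ at the vertices of a triangulation and be affine on its simplices. Then $\Phi'$ is $BV$-continuous, it converges to $\Phi$ uniformly in $L^1$ as the mesh tends to zero, and
\begin{equation}\label{eq:affine}
\mu_{\Phi'(x)}\le\sum_i\lambda_i\,\mu_{\Phi(v_i)}\qquad\text{for }x=\sum_i\lambda_iv_i .
\end{equation}
On a subcomplex where $\Phi$ is already $BV$-continuous, we join $\Phi$ to $\Phi'$ by segments, with arbitrarily small increase of $E$ and $I$.

An \emph{admissible sequence} $\Phi=(\Phi_j)$ consists of maps $\Phi_j:X_j\to\U$ with $\sup I(\Phi_j)\to0$ and with finite \emph{level}
\[
\limsup_{j\to\infty}\,\sup_xE(\Phi_j(x)).
\]
Here $X_j$ is a subcomplex of a uniform cubical subdivision of $[0,1]^m$, and $m$ does not depend on $j$. In the closed case, $\Phi_j$ is instead an odd map on a double cover of $X_j$, and homotopies are odd as well. The \emph{critical set} $\K(\Phi)$ is the compact set of subsequential limits of varifolds $V_{\Phi_j(x_j)}$ whose mass equals the level. A \emph{descending homotopy} of $\Phi$ is a sequence of homotopies $H_j$, starting at $\Phi_j$, such that
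\[
\sup I(H_j)\to0,\qquad E(H_j(x,t))\le E(\Phi_j(x))+o(1)\quad\text{uniformly in }(x,t).
\]
Descending homotopies can be concatenated.

In the pinned case, we call $\ell$ a \emph{contractible level} if, for every $m\geq1$, every admissible sequence on $\partial[0,1]^m$ of level at most $\ell$ extends to an admissible sequence on $[0,1]^m$ of level at most $\ell$. We call such an extension a \emph{filling}.

\begin{proposition}\label{prop:straight}
For every $D\in\mathcal D$ and every datum $\beta$, each $\ell\ge\Lambda(\beta)$ is a contractible level.
\end{proposition}

This will be proved in Section~5. Let $(P_k)$ denote the assertion for all $D\in\mathcal D$ and all data with at most $2k$ ends; $(P_{-1})$ is vacuous. The disjoint chords $q_1q_2,\ q_3q_4,\dots$ define a function $u_\beta\in\U$ with $I(u_\beta)=0$ and $E(u_\beta)\le\Lambda(\beta)$. We need the following uniform consequence of $(P_k)$.

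\begin{lemma}\label{lem:contract}
Assume $(P_k)$. Let $D_0$ be $M$ or an element of $\mathcal D$, let $y\in D_0$, and let $J\subset(0,\rho]$ be a compact interval. Given $m$, $C$ and $\eps>0$, there is $\eta>0$ with the following property. Let $D=D_0\cap B_s(y)$ with $s\in J$, let $\beta$ be a datum on $D$ with at most $2k$ ends, and let $\Phi:X\to\U(D)$ be a map on a finite complex of dimension at most $m$, with $E(\Phi)\le C$ and $I(\Phi)<\eta$. Then there is a homotopy $H$ from $\Phi$ to the constant map $u_\beta$ such that
\[
I(H(x,t))<\eps,\qquad E(H(x,t))\le\max\{E(\Phi(x)),\Lambda(\beta)\}+\eps .
\]
\end{lemma}

\begin{proof}
We first claim that for every dimension and every $\eps>0$ there is $\eta>0$ such that any map of a sphere with $E<\ell+\eta$ and $I<\eta$ extends to the ball with $E<\ell+\eps$ and $I<\eps$. The claim is uniform in $s$, $\beta$ and $\ell\geq\Lambda(\beta)$, for $\ell$ in a bounded range.

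Suppose that it fails for $\eta=1/j$, with domains $D_j$, data $\beta_j$, levels $\ell_j$ and maps $\Phi_j$. We may assume that $\ell_j\to\ell$ and that $D_j$ converges to a domain $D_\infty$ of the same family. Choose a chart in which these domains are convex, with the origin in $\inte D_\infty$. Regard the data as functions of the polar angle, and use them to extend elements of $\U$ outside their domains. Along a subsequence, $\beta_j\to\beta_\infty$ in $L^1$. The ends of $\beta_\infty$ are the limits of the ends of $\beta_j$, with coincident pairs removed. So $\beta_\infty$ has at most $2k$ ends, and $\Lambda(\beta_\infty)\le\ell$.

Choose $\lambda_j\downarrow1$ with $D_j\subset\lambda_j\inte D_\infty$ and $D_\infty\subset\lambda_j\inte D_j$. The formula $u\mapsto u(\lambda_j\,\cdot)$ defines continuous maps $T_j:\U(D_j)\to\U(D_\infty)$ and $T_j':\U(D_\infty)\to\U(D_j)$. On functions of bounded energy they increase $E$ by $o(1)$: the dilation is almost isometric, the added radial segments are short, and $\beta_j-\beta_\infty\to0$. They multiply $I$ by a bounded factor, and $\|T_j'T_ju-u\|_{L^1}=o(1)$ uniformly. By $(P_k)$, the sequence $T_j\Phi_j$ has a filling of level at most $\ell$. Apply $T_j'$ to it, and join $T_j'T_j\Phi_j$ to $\Phi_j$ by segments. This fills $\Phi_j$ with $E\le\ell+o(1)$ and $I=o(1)$, a contradiction.

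Now put $e(x)=\max\{E(\Phi(x)),\Lambda(\beta)\}$. Using the claim, choose $\eps/2=\eps_m>\dots>\eps_0>\eps_{-1}=\eta$ so that $(\eps_i,\eps_{i-1})$ is an allowed pair $(\eps,\eta)$ for spheres of dimension $i$. Triangulate $X$ so that $e$ oscillates by less than $\eps/2$ on each simplex. By induction on $i$, extend $H$ over $\sigma\times[0,1]$ for each $i$-simplex $\sigma$, with $E(H)<\max_\sigma e+\eps_i$ and $I(H)<\eps_i$.
\end{proof}

\section{Stationarity and density bounds}

This section concerns the pinned case, with ends $q_1,\dots,q_{2k}$. A varifold $V$ on $D$ is called \emph{stationary} if
\begin{equation}\label{eq:stat}
\delta V(Y):=\sum_{i=1}^{2k}\|Y(q_i)\|-\int\dv_\tau Y\,dV\ge0
\end{equation}
for all fields $Y=hZ_z$ with $z\in D$ and $h\ge0$ smooth. By continuity, it suffices to consider $z\in\inte D$.

\begin{lemma}\label{lem:tight}
Let $\Phi$ be an admissible sequence of level $c$. There is a descending homotopy to a sequence $\Phi'$ such that every subsequential limit of mass $c$ of measures $\mu_{\Phi'_j(x_j)}$ is the weight of a stationary varifold.
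\end{lemma}

\begin{proof}
Let $Y=hZ_z$, with $z\in\inte D$, have flow $\varphi_t$. Extend $u\in\U$ outside $D$ by making it constant, equal to $\beta$, along the geodesic rays from $z$. For small $t\ge0$ put $T_Y^tu=(u\circ\varphi_t)|_D$. The flow moves points outward along these rays. So the varifold of $T^t_Yu$ is obtained from $V_u$ by adding the segments from $q_i$ to $\varphi_t(q_i)$ and transporting the result by $\varphi_{-t}$. It depends continuously on $(V_u,t)$, and
\[
E(T^t_Yu)=E(u)+t\,\delta V_u(Y)+o(t),\qquad I(T^t_Yu)\le(1+Ct)I(u),
\]
uniformly for $E(u)\le c+2$.

Fix $\theta>0$, and consider the compact space of varifolds of mass at most $c+1$. We can find fields $Y_1,\dots,Y_N$ as above, continuous functions $0\le\chi_a\le1$ on this space, and $\kappa>0$ with two properties. First, $\delta V(Y_a)\le-\kappa$ on the support of $\chi_a$. Second, $\max_a\chi_a(V)=1$ whenever $V$ has distance at least $\theta$ from the stationary varifolds.

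Apply to $\Phi_j(x)$ the maps $T_{Y_a}^{t_a}$ in succession, where $t_a=t\chi_a(V_{\Phi_j(x)})$ and $0\le t\le t_0$. If $t_0$ is small, independently of $j$, then the varifold moves by less than $\theta$, the quantity $I$ at most doubles, and $E$ decreases by at least $\frac12\kappa\sum_at_a$. Let $\Psi_j$ be the map at $t=t_0$. If $E(\Psi_j(x_j))\to c$, then for large $j$ the varifold of $\Psi_j(x_j)$ lies within $2\theta$ of a stationary one.

This homotopy is continuous in $L^1$, and its energy measures are weakly continuous. Replace it by a sufficiently fine affine interpolation, with final map $\Phi_j'$. By \eqref{eq:affine}, $\mu_{\Phi_j'(x)}$ is bounded above by a measure that is weakly within $o(1)$ of $\mu_{\Psi_j(x)}$, and the latter has mass at most $c+o(1)$. So if $E(\Phi'_j(x_j))\to c$, the measures $\mu_{\Phi_j'(x_j)}$ and $\mu_{\Psi_j(x_j)}$ have the same limits. Finally, let $\theta=\theta_j$ tend to zero sufficiently slowly.
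\end{proof}

For $y\in D$, put $b(y)=1$ if $y$ is an end and $b(y)=0$ otherwise.

\begin{lemma}\label{lem:density}
Let $V$ be stationary, with weight $\mu$. If $\mu(D)\ne S(\beta)$, then
\begin{equation}\label{eq:density}
\limsup_{s\to0}\frac{\mu(B_s(y))}s<2k-b(y)\qquad\text{for every }y\in D .
\end{equation}
\end{lemma}

\begin{proof}
Let $r=d(y,\cdot)$, $a(s)=\mu(B_s(y))$ and $b=b(y)$. We use small radii $s$ with $\mu(\partial B_s(y))=0$. By approximation, \eqref{eq:stat} applies to $Y=\min\{r/s,1\}\partial_r$. Since $\dv_\tau Z_y\to1$ as $r\to0$, it gives
\[
(1-o(1))\frac{a(s)}s+\int_{\{r>s\}}\dv_\tau\partial_r\,dV\le2k-b .
\]
Suppose that \eqref{eq:density} fails at $y$. By Lemma~\ref{lem:geom}, $V$ is then concentrated on radial directions, $\mu(\{y\})=0$, and $a(s)/s\to2k-b$ along a sequence of radii.

Let $\psi$ be smooth, zero near $y$, with $|\psi|\le1$. In radial directions, $\dv_\tau(f\partial_r)=\partial_rf$. Test \eqref{eq:stat} with $(\min\{r/s,1\}-\psi)\partial_r$ and let $s\to0$ along the sequence. Doing the same with $-\psi$, we obtain
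\[
\int\partial_r\psi\,d\mu=\sum_i\psi(q_i)=\sum_i\int_{[y,q_i]}\partial_r\psi .
\]
Every smooth function vanishing near $y$ is a multiple of such a $\partial_r\psi$ on $D$. Hence $V$ is the sum of the geodesic segments $[y,q_i]$, and $\mu(D)=\sum_id(y,q_i)$.

For $z\in D$, test \eqref{eq:stat} with $hZ_z$, where $h=1$ near $y$ and $h=0$ near the ends different from $y$. Put $v=\exp_y^{-1}z$, let $N$ be the norm at $y$, and let $e_i$ be the initial direction of $[y,q_i]$. The first variation formula for length gives
\[
b\|v\|-\sum_{q_i\ne y}DN(e_i)\cdot v\ge0 .
\]
The left side is the one-sided derivative of $\sum_id(\cdot,q_i)$ at $y$ in the direction $v$. This sum is convex along geodesics, so $y$ minimizes it over $D$. Thus $\mu(D)=S(\beta)$, contrary to the assumption.
\end{proof}

\section{Rigidity and classification of irreducible varifolds}

We return to both settings. Put $n_*=2k$ in the pinned case and $n_*=\infty$ in the closed case, where also $b\equiv0$.

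For each $y\in D$ fix $r_y\in(0,\rho)$ so small that the following holds for $s<r_y$. The ball $B_s(y)$ contains no end other than $y$. It lies in $\inte D$ if $y\in\inte D$, and its boundary crosses $\partial D$ transversally at exactly two points if $y\in\partial D$. We write
\[
D_s=D\cap B_s(y)\in\mathcal D,\qquad\Gamma_s=D\cap\partial B_s(y),
\]
and denote by $u^+$ the trace of $u$ on $\Gamma_s$ from outside the ball.

\begin{definition}\label{def:red}
A nondegenerate compact interval $J\subset(0,r_y)$ is \emph{reducible} for $V$ at $y$ if there is $\eps>0$ with the following property. For every $u\in\U$ with $\dist(V_u,V)<\eps$ and $I(u)<\eps$, there are $s\in J$ and a datum $\beta'$ on $D_s$, equal to $\beta$ on $\partial D_s\setminus\Gamma_s$, such that
\begin{enumerate}
\item[(i)] $\beta'$ has fewer than $\min\{n_*,1/\eps\}$ ends;
\item[(ii)] $\int_{\Gamma_s}|u^+-\beta'|\,d\mathcal H^1_g\le I(u)^{1/2}$;
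\item[(iii)] $\mu_u(D_s)>\Lambda(\beta')+\eps$.
\end{enumerate}
We call $V$ \emph{irreducible at $y$} if some interval $(0,r_0)$ contains no reducible interval.
\end{definition}

\begin{lemma}\label{lem:local}
Let $V$, with weight $\mu$, be irreducible at $y$. In the pinned case assume also that \eqref{eq:density} holds at $y$. Then there are $r_1>0$ and an integer $\Theta\geq0$ such that $V$ is concentrated on radial directions in $B_{r_1}(y)$ and
\[
\mu(B_s(y))=\Theta s\qquad\text{for }0<s\le r_1 .
\]
If $y\in\inte D$, then $\Theta$ is even and $\mu\llcorner B_{r_1}(y)$ is invariant under the reflection $\exp_y(v)\mapsto\exp_y(-v)$. If $y\in\partial D$, then $\Theta=b(y)$.
\end{lemma}

\begin{proof}
Write $a(s)=\mu(B_s(y))$ and $b=b(y)$. Decrease $r_0$ so that $a(s)/s<n_*-b$ on $(0,r_0)$. Let $N(s)$ be the least integer with
\[
N(s)\ge a(s)/s,\qquad N(s)\equiv b\pmod 2 .
\]

\emph{Step 1: counting ends on circles.} Let $J=[s_1,s_2]\subset(0,r_0)$, where $a$ is continuous at $s_1$ and $s_2$. Since $J$ is not reducible, there are $u_j\in\U$ with $V_{u_j}\to V$ and $I(u_j)\to0$ such that
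\begin{equation}\label{eq:noexcess}
\mu_{u_j}(D_s)\le\Lambda(\beta')+1/j
\end{equation}
whenever $s\in J$ and $\beta'$ satisfy (i) and (ii) with $\eps=1/j$.

Give $J\times(-1,1)$ the measure $ds\,dt/2$. For almost every $(s,t)$, define a datum $\beta_j^{s,t}$ on $D_s$ by $\sgn(u_j-t)$ on $\Gamma_s$ and by $\beta$ elsewhere. Let $n_j(s,t)$ be the number of its ends on $\Gamma_s$. It has $n_j+b$ ends in total, so
\[
n_j\equiv b\pmod2,\qquad\Lambda(\beta_j^{s,t})\le n_js .
\]
Let $\nu_j$ be the integral over $(s,t)$ of the counting measure of these $n_j$ points. By slicing and the coarea formula, $\nu_j$ is the weight of $|dr(\tau)|V_{u_j}\llcorner\{r\in J\}$. In particular, $\nu_j\le\mu_{u_j}$.

The identity
\begin{equation}\label{eq:threshold}
\frac12\int_{-1}^1|u-\sgn(u-t)|\,dt=1-u^2
\end{equation}
shows that (ii) fails for $\beta_j^{s,t}$ only on a set of measure $O(I(u_j)^{1/2})$. Along a subsequence, therefore, (ii) holds at almost every $(s,t)$ for all large $j$. For such $j$, either $n_j+b\ge\min\{n_*,j\}$, or \eqref{eq:noexcess} gives $n_js\ge\mu_{u_j}(D_s)-1/j$. Taking parity into account, we obtain $\liminf_jn_j(s,t)\ge N(s)$ almost everywhere. By Fatou's lemma,
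\begin{equation}\label{eq:chain}
\int_JN(s)\,ds\le\lim_j\nu_j(D)=\int_{\{r\in J\}}|dr(\tau)|\,dV\le a(s_2)-a(s_1).
\end{equation}

\emph{Step 2: equality.} By \eqref{eq:chain}, $da\ge N\,ds\ge(a/s)\,ds$ as measures on $(0,r_0)$. Thus $a(s)/s$ is nondecreasing, and it has a finite limit $\Theta$ as $s\to0$. Suppose that $a(s)>\Theta s$ for all $s>0$. Then $N\ge\lfloor\Theta\rfloor+1$, so $a(s)\ge(\lfloor\Theta\rfloor+1)s$, contradicting the definition of $\Theta$. Hence $a(s)=\Theta s$ on some interval $(0,r_1]$.

On this interval \eqref{eq:chain} forces $N=\Theta$. So $\Theta$ is an integer congruent to $b$ modulo $2$, and equality holds in \eqref{eq:chain} for $J\subset(0,r_1]$. It follows that $V$ is concentrated on radial directions, that $n_j\to\Theta$ in $L^1(J\times(-1,1))$, and that $\nu_j$ converges weakly to $\mu\llcorner\{r\in J\}$.

\emph{Step 3: symmetry.} Consider the set of $(s,t)$ where $n_j=\Theta$ and (ii) holds. Its complement has measure $o(1)$ and contributes $o(1)$ to $\nu_j$. Since $\Theta+b<n_*$, inequality \eqref{eq:noexcess} applies on this set and gives $\Lambda(\beta_j^{s,t})\ge\Theta s-o(1)$ uniformly. Hence, in a longest matching, each pair not containing $y$ consists of two points of $\Gamma_s$ at distance $2s-o(1)$. By uniqueness of minimizing geodesics, these points are within $o(1)$ of being reflections of each other.

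If $y\in\inte D$, passing to the limit in $\nu_j$ gives the symmetry of $\mu$. If $y\in\partial D$, strict convexity prevents a point of $\Gamma_s$ and its reflection from both lying in $D$. By compactness, no such pair exists for large $j$. Thus $\Theta\le b$, and parity gives $\Theta=b$.
\end{proof}

\begin{proposition}\label{prop:class}
Let $V$ be irreducible at every point of $D$.
\begin{enumerate}
\item[(a)] In the closed case, $V$ is a finite sum of primitive closed geodesics with positive integer multiplicities.
\item[(b)] In the pinned case, if \eqref{eq:density} holds, then $V$ is the sum of the chords of a matching. In particular, its mass is at most $\Lambda(\beta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:local}, the support of $\mu$ meets $\partial D$ only at the ends. Fix $y\in D$, and let $y'\neq y$ be a point of the support in $\inte B_{r_1}(y)$. Then $y'\in\inte D$. Near $y'$, the varifold $V$ is concentrated on directions that are radial both from $y$ and from $y'$. So there $\mu$ is supported on the geodesic through $y$ and $y'$. The symmetry and linear growth at $y'$ show that $\mu$ is $\Theta(y')/2$ times the length measure of this geodesic near $y'$.

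The multiplicity is therefore a locally constant integer along each radius from $y$. Consequently, near $y$, the varifold $V$ is a finite sum of radii with positive integer multiplicities. At an interior point opposite radii have the same multiplicity. At an end there is exactly one radius, and its multiplicity is one.

By compactness, $V$ is a finite graph of geodesic arcs, each of which continues straight through every interior vertex with the same multiplicity. In the closed case every such continuation closes up. In the pinned case it leaves $D$ in both directions, necessarily through ends, and each end is used exactly once.
\end{proof}

\section{Deformation and contraction of families}

\begin{lemma}\label{lem:deform}
Assume $(P_{k'})$ for all $k'$ with $2k'<n_*$. Let $\Phi$ be an admissible sequence of level $c$, and suppose that no $V\in\K(\Phi)$ is irreducible at every point. Then there is a descending homotopy from $\Phi$ to a sequence of level less than $c$.
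\end{lemma}

\begin{proof}
\emph{Step 1: choice of annuli.} Let $K=5^m$. For each $V\in\K(\Phi)$ choose a point $y$ and intervals $J_1,\dots,J_K$, reducible at $y$, with $\min J_a>3\max J_{a+1}$. They determine a list of $K$ annuli $\{d(y,\cdot)\in J_a\}$ in $M$, with outer radii $\max J_a$.

Cover $\K(\Phi)$ by finitely many of the neighborhoods provided by Definition~\ref{def:red}. We obtain $\eps,\theta>0$ and finitely many lists with the following property. For large $j$, each $u=\Phi_j(x)$ with $E(u)\ge c-\theta$ has a list such that (i)--(iii) can be satisfied, with the constant $\eps$, for each of its $K$ intervals.

Subdivide $X_j$ into cubes of side $h$. For a vertex $v$, put
\[
O_v=\{x\in X_j:|x-v|_\infty\le h\},\qquad O_v'=\{x\in X_j:|x-v|_\infty\le h/2\}.
\]
The sets $O'_v$ cover $X_j$, and each $O_v$ meets fewer than $K$ others. Take $h$ so small that $\Phi_j$ oscillates by at most $1/j$ in $BV$ on each $O_v$. In the closed case we also require $O_v$ to be evenly covered. We then work on one lift of $O_v$ and extend the construction to the other by oddness.

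Call $v$ \emph{high} if $E(\Phi_j(v))\ge c-\theta$. We assign to each high vertex an annulus $A_v$ from its list, so that
\begin{equation}\label{eq:disjoint}
A_v\cap A_w=\varnothing\qquad\text{if }v\ne w\text{ and }O_v\cap O_w\ne\varnothing .
\end{equation}
Among the lists of the vertices not yet served, choose an annulus of least outer radius and assign it to its vertex. Delete the annuli that meet it from the lists of the neighboring vertices, and repeat. Any two annuli of one list are farther apart than twice the smaller of their outer radii. So at most one annulus is deleted from each list at each step, and no list is exhausted.

For each high $v$, apply Definition~\ref{def:red} to $\Phi_j(v)$ and $A_v$. This gives a ball $B_v$ with $\partial B_v\subset A_v$, a domain $D_v=D\cap B_v$, and a datum $\beta_v$ with fewer than $\min\{n_*,1/\eps\}$ ends. By continuity of traces, uniformly for $x\in O_v$,
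\begin{equation}\label{eq:gain}
\int_{D\cap\partial B_v}|\Phi_j(x)^+-\beta_v|=o(1),\qquad\Lambda(\beta_v)\le\mu_{\Phi_j(x)}(D_v)-\eps+o(1).
\end{equation}
By \eqref{eq:disjoint}, the balls of neighboring vertices are disjoint, or one lies in the interior of the other. If $B_w\subset\inte B_v$, then $A_w\subset\inte B_v$, so $A_w$ has smaller outer radius than $A_v$.

\emph{Step 2: contraction in the balls.} Order the finitely many annuli by increasing outer radius. We perform one round for each annulus $A$, treating all $v$ with $A_v=A$ at once. Their sets $O_v$ are disjoint by \eqref{eq:disjoint}, and the number of rounds does not depend on $j$.

At a given stage, call a Borel set $T\subset D$ \emph{saturated at $x$} if it contains or misses each $D_w$ that has already been treated and has $x\in O_w$. We show by induction that the current map $\Psi$ has $\sup I(\Psi)=o(1)$, that $\Psi(x)=\Phi_j(x)$ outside these sets $D_w$, and that
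\begin{equation}\label{eq:sat}
\mu_{\Psi(x)}(T)\le\mu_{\Phi_j(x)}(T)+o(1)\qquad\text{for all $T$ saturated at }x .
\end{equation}

Suppose that $v$ is to be treated and $x\in O_v$. Every earlier ball relevant to $x$ lies in $\inte B_v$ or misses $B_v$. So $D_v$ and $D\setminus D_v$ are saturated, and $\Psi(x)=\Phi_j(x)$ near $\partial B_v$. Apply Lemma~\ref{lem:contract} to the map $x\mapsto\Psi(x)|_{D_v}$ on $O_v$, with datum $\beta_v$ and with errors tending to zero as $j\to\infty$. Let $H_v$ be the resulting homotopy. Choose a continuous function $0\le\phi_v\le1$ on $X_j$ that equals one on $O_v'$ and vanishes outside $O_v$. For $0\le t\le1$, replace $\Psi(x)$ on $D_v$ by $H_v(x,t\phi_v(x))$.

The new energy measure $\mu'$ agrees with the old one outside $D_v$. By the first part of \eqref{eq:gain}, restricting and gluing change the energy on $D_v$ by $o(1)$. Hence
\[
\mu'(D_v)\le\max\{\mu_{\Psi(x)}(D_v),\Lambda(\beta_v)\}+o(1),
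\]
and $\mu'(D_v)\le\Lambda(\beta_v)+o(1)$ when $t=1$ and $x\in O_v'$. If $T$ is saturated, so is $T\setminus D_v$. Together with \eqref{eq:gain}, this shows that \eqref{eq:sat} persists. Applying \eqref{eq:sat} to $D\setminus D_v$, we also get
\[
\mu'(D)\le\max\{E(\Psi(x)),\,E(\Phi_j(x))-\eps\}+o(1),
\]
and $\mu'(D)\le E(\Phi_j(x))-\eps+o(1)$ when $t=1$ and $x\in O_v'$.

Thus the homotopy is descending, and a gain of $\eps$, once obtained, survives the later rounds. A point $x\in O_v'$ ends with energy at most $c-\eps+o(1)$ if $v$ is high, and at most $c-\theta+o(1)$ otherwise.
\end{proof}

\begin{lemma}\label{lem:push}
Assume $(P_{k-1})$, and let $\beta$ have $2k$ ends. Suppose that $\ell\ge\Lambda(\beta)$ and $S(\beta)\notin(\ell,c]$. Then every admissible sequence of level at most $c$ has a descending homotopy to a sequence of level at most $\ell$.
\end{lemma}

\begin{proof}
Let $c'$ be the infimum of the levels reachable by descending homotopies. A diagonal sequence attains it. Suppose that $c'>\ell$, so that $c'>\Lambda(\beta)$ and $c'\ne S(\beta)$.

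Apply Lemma~\ref{lem:tight} to this sequence. The level remains $c'$, by minimality. By Lemma~\ref{lem:density}, every $V$ in the new critical set satisfies \eqref{eq:density}. By Proposition~\ref{prop:class}(b), none of them is irreducible at every point. Lemma~\ref{lem:deform} now lowers the level, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:straight}]
Assume $(P_{k-1})$, and consider data with $2k$ ends. We first record a consequence of Lemma~\ref{lem:push}.
\begin{itemize}
\item[$(*)$] Let $\ell\ge\Lambda(\beta)$. If a sequence of spheres of level at most $\ell$ has a filling of level at most $c$, and $S(\beta)\notin(\ell,c]$, then it has a filling of level at most $\ell$.
\end{itemize}
Indeed, lower the filling by Lemma~\ref{lem:push}. The homotopy is descending, so its restriction to the boundary sphere stays at level at most $\ell$. Attach this restriction as a collar.

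\emph{Step 1: levels $\ell\geq S(\beta)$.} Every admissible sequence of spheres has a filling of finite level. To see this, move a coordinate line across $D$ and replace $\Phi_j(x)$ by $u_\beta$ on one side of it. This is an $L^1$-continuous contraction that does not increase $I$ and has bounded energy, and we apply affine interpolation to it. By $(*)$, every $\ell\ge S(\beta)$ is contractible.

This finishes the proof if $\Lambda(\beta)=S(\beta)$. That equality always holds for $k\le2$, since two crossing chords have a common point.

\emph{Step 2: a path along which $\Lambda<S$.} Suppose that $\Lambda(\beta)<S(\beta)$, so that $k\ge3$. Chords with distinct endpoints and a common point cross one another. Hence the only matching whose chords can be concurrent is the one that joins $q_i$ to $q_{i+k}$.

Let $z$ be the crossing point of two of its chords. Some third chord misses $z$, and we relabel cyclically so that it is $q_1q_{k+1}$. Move $q_1$ along $\partial D$ to the neighboring end on the side of this chord opposite to $z$, keeping the other ends fixed. This gives data $\beta^t$, $0\le t\le1$, with $\beta^0=\beta$. The datum $\beta^1$ has $2k-2$ ends.

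Define $\Lambda(t)$ and $S(t)$ using all $2k$ points, including the repeated point at $t=1$. These functions are continuous, and $\Lambda(\beta^1)\le\Lambda(1)$. For $t<1$ the moving chord misses $z$, so $\Lambda(t)<S(t)$. At $t=1$, a common point of the chords of a matching would have to be the repeated boundary point. As $k\ge3$, some chord does not have this point as an endpoint, and misses it by strict convexity. Hence $\Lambda(1)<S(1)$ as well. Choose $\delta>0$ with
\[
\Lambda(t)+2\delta<S(t)\qquad\text{for all }t\in[0,1].
\]

\emph{Step 3: continuation.} The energies $E_t$ associated with the data $\beta^t$ are defined on the same space $\U(D)$, and $|E_t-E_{t'}|\le C\|\beta^t-\beta^{t'}\|_{L^1}$. Choose $0=t_0<\dots<t_N=1$ so that
\[
|E_{t_i}-E_{t_{i+1}}|\le\delta,\qquad|\Lambda(t_i)-\Lambda(t_{i+1})|\le\delta .
\]
We prove by downward induction on $i$ that every $\ell\ge\Lambda(t_i)$ is contractible for $\beta^{t_i}$. For $i=N$ this follows from $(P_{k-1})$.

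Let $i<N$. By Step~1 we may assume that $\ell<S(t_i)$. Take a sequence of spheres of $E_{t_i}$-level at most $\ell$, and lower it to the level $\Lambda(t_i)$ by Lemma~\ref{lem:push}. Its $E_{t_{i+1}}$-level is then at most $\Lambda(t_i)+\delta$. This number is at least $\Lambda(t_{i+1})$, so by the induction hypothesis there is a filling of $E_{t_{i+1}}$-level at most $\Lambda(t_i)+\delta$. Consequently the original sequence has a filling of $E_{t_i}$-level at most
\[
\max\{\ell,\Lambda(t_i)+2\delta\}<S(t_i).
\]
By $(*)$, it has one of level at most $\ell$. The case $i=0$ gives $(P_k)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We now work in the closed case, with $m=2p+1$. Let $\tilde\omega_p$ be the infimum of the levels of admissible sequences defined on $p$-parameter spaces.

\begin{proposition}\label{prop:compare}
We have $\omega_p(M,F)=\tilde\omega_p=\lim_{\eps\to0}c_{\eps,p}/\sigma_W$. The value of $\omega_p$ is unchanged if its definition is restricted to $BV$-continuous maps.
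\end{proposition}

\begin{proof}
\emph{Step 1: upper bounds for $\tilde\omega_p$.} The condition $w^p\ne0$ survives restriction to the $p$-skeleton. This skeleton embeds in $(0,1)^{2p+1}$ and is a retract of a cubical neighborhood. So we may always use parameter spaces of the kind allowed in admissible sequences. Affine interpolation then gives $\tilde\omega_p\le\omega_p$.

For $u\in H^1(M)$, truncate to $[-1,1]$ and put $\hat u=(3u-u^3)/2$. The inequality of Modica and Mortola and the bound $1-\hat u^2\le4W(u)$ give
\begin{equation}\label{eq:MM}
\sigma_WE(\hat u)\le E_{\eps,F}(u),\qquad I(\hat u)\le4\eps E_{\eps,F}(u).
\end{equation}
The map $u\mapsto\hat u$ is odd and continuous into $L^1$. Hence $\sigma_W\tilde\omega_p\le\liminf_{\eps\to0}c_{\eps,p}$.

It remains to construct, for every $\delta\in(0,1)$, families of sets and of phase fields with normalized energy at most $\tilde\omega_p+C\delta$. Below, $C$ depends only on $M$, $F$ and $p$.

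\emph{Step 2: a sweep with short cuts.} Subdivide a fixed smooth quadrangulation of $M$ into cells of diameter at most $\delta$, and let $G$ be the union of their edges. Fill the cells one at a time. In each cell fill the lower left, lower right, upper left and upper right quarters in this order, each recursively by the same rule.

We obtain increasing sets $R_t$ with $R_0=\varnothing$ and $R_1=M$. The boundary $\partial R_t$ lies in the union of $G$ and one monotone staircase of length at most $C\delta$. For $t'-t$ small, $R_{t'}\setminus R_t$ has small perimeter and lies in two small dyadic squares. Together with the trace inequality, this shows that $(u,t)\mapsto u1_{R_t}$ is continuous from $\U\times[0,1]$ to $\U$.

Take a finite-dimensional family of diffeomorphisms near the identity that moves each point in all directions. Averaging over this family shows that, for any closed set $N$, one of them carries $G$ to a graph meeting $N$ in length at most $C_\delta|N|$. Here $|N|$ is the area, and $C_\delta$ is independent of $N$. So whenever $|N|\le\delta/C_\delta$, we can choose the sweep so that
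\begin{equation}\label{eq:cut}
\mathcal H^1_g(G\cap N)\le\delta,\qquad\mathcal H^1_g(\partial R_t\cap N)\le C\delta\quad\text{for all }t .
\end{equation}

\emph{Step 3: values at the vertices.} Let $K$ be large, depending on $\delta$. Choose an odd map $\Phi:\tilde X\to\U$, on a $p$-parameter space of dimension at most $m$, with $E(\Phi)\le\tilde\omega_p+\delta$ and $K\,I(\Phi)\le\delta$. Triangulate $X$ so that $K\|\Phi(v)-\Phi(v')\|_{L^1}\le\delta$ for adjacent vertices of $\tilde X$. Put
\[
J_v(u)=E(u)+K\|u-\Phi(v)\|_{L^1},\qquad J_v^\eps(u)=\frac{E_{\eps,F}(u)}{\sigma_W}+K\|u-\Phi(v)\|_{L^1},
\]
and let $a_v$ be the infimum of $J_v$ on $BV(M;\{\pm1\})$. The coarea formula and \eqref{eq:threshold} give $a_v\le\tilde\omega_p+2\delta$. By \eqref{eq:MM}, compactness in $BV$ and lower semicontinuity,
\begin{equation}\label{eq:liminf}
J_v^\eps(u)\ge a_v-o(1)\qquad\text{as }\eps\to0,\text{ uniformly in }u\in H^1(M),\ |u|\le1 .
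\end{equation}

Choose functions $\chi_v$ with values $\pm1$ and smooth jump curves, oddly in $v$, such that $J_v(\chi_v)\le a_v+\delta$. For adjacent vertices we have $|J_v-J_{v'}|\le\delta$, $|J^\eps_v-J^\eps_{v'}|\le\delta$ and $\|\chi_v-\chi_{v'}\|_{L^1}\le C/K$.

For a simplex $\sigma$, let $N_\sigma$ be the closed set consisting of the jump curves of the $\chi_v$, $v\in\sigma$, and of the points where two of these functions differ. Its area is at most $C/K$. So, for large $K$, there is a sweep satisfying \eqref{eq:cut} for $N_\sigma$.

Let $\chi_v^\eps$ be the usual recovery sequence \cite{Bou}. It is the one-dimensional profile, truncated at distance $\sqrt\eps$, composed with a signed distance $d_v$ satisfying $F(x,\nabla d_v)=1$. Thus $J_v^\eps(\chi_v^\eps)\to J_v(\chi_v)$.

\emph{Step 4: extension over the simplices.} By induction on the dimension of $\sigma$, we extend these values to odd continuous maps $u$, into $BV(M;\{\pm1\})$, and $u^\eps$, into $H^1(M)$. On $\sigma$ they will have the following properties, for each vertex $v$ of $\sigma$:
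\begin{itemize}
\item $u=\chi_v$ outside $N_\sigma$, and $J_v(u)\le a_v+C\delta$;
\item $u^\eps=\chi_v$ outside a neighborhood $N_\sigma^\eps$ that shrinks to $N_\sigma$ as $\eps\to0$;
\item $|u^\eps|\le1$, $|\nabla u^\eps|\le C/\eps$, and $J^\eps_v(u^\eps)\le a_v+C\delta+o(1)$.
\end{itemize}

Fix a vertex $v$, and regard $\sigma$ as the cone over $\partial\sigma$, with coordinates $(y,t)$ and apex at $t=1$. Put
\[
u(y,t)=1_{R_t}\chi_v+(1-1_{R_t})u(y),\qquad u'(y,t)=1_{R_t}u(y)+(1-1_{R_t})\chi_v .
\]
These two functions only exchange the values of $u(y)$ and $\chi_v$, and any new jumps lie in $\partial R_t\cap N_\sigma$. By \eqref{eq:cut},
\[
J_v(u(y,t))+J_v(u'(y,t))\le J_v(u(y))+J_v(\chi_v)+C\delta .
\]
Since $J_v(u'(y,t))\ge a_v$, the required bound on $J_v(u(y,t))$ follows.

For $u^\eps$, use the same formulas with $\chi_v^\eps$ and $u^\eps(y)$, replacing $1_{R_t}$ by its mollification at scale $\eps$. Outside the $\eps$-neighborhood of $\partial R_t$ the two values are again exchanged, and outside $N^\eps_\sigma$ the energy densities vanish. The remaining set has area at most $\eps(C\delta+o(1))$, uniformly in $t$, by \eqref{eq:cut} and the length bound on the staircase. The energy densities are at most $C/\eps$ there. The sum of the two $L^1$ terms does not increase, by convexity. So the last displayed inequality holds for $J_v^\eps$ up to $o(1)$, and \eqref{eq:liminf} gives the required bound.

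We use the same sweep on the two lifts of each simplex, so the maps are odd. After at most $m$ steps we obtain
\[
\sup E(u)\le\tilde\omega_p+C\delta,\qquad\limsup_{\eps\to0}\,\sup E_{\eps,F}(u^\eps)\le\sigma_W(\tilde\omega_p+C\delta).
\]
Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By a diagonal argument, there is an admissible sequence $\Phi$ on $p$-parameter spaces whose level is $\tilde\omega_p$. No descending homotopy can lower this level. Proposition~\ref{prop:straight} gives $(P_k)$ for every $k$. Lemma~\ref{lem:deform} therefore shows that some $V\in\K(\Phi)$ is irreducible at every point of $M$. By Proposition~\ref{prop:class}(a), $V$ is a sum $\sum_im_i\gamma_i$ of primitive closed geodesics with positive integer multiplicities. Its mass is $\tilde\omega_p$, and Proposition~\ref{prop:compare} gives the conclusion.
\end{proof}

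\begin{proof}[Proof of Corollary~\ref{cor:zoll}]
If $F\le\lambda F'$, then $\omega_p(S^2,F)\le\lambda\,\omega_p(S^2,F')$. So $\omega_p(S^2,F_t)/L$ is continuous in $t$. It is an integer by Theorem~\ref{thm:main}, and hence is constant. Its value at $t=0$ is $\lfloor\sqrt p\rfloor$, because the unit round sphere has $p$-width $2\pi\lfloor\sqrt p\rfloor$ by \cite[Theorem 1.4]{CM}.

A Crofton metric is given by $\|\tau\|=\int_{S^2\cap x^\perp}|\xi\cdot\tau|f(\xi)\,d\mathcal H^1(\xi)$. As a function $N(\theta)$ of the angle of a round unit vector $\tau$, it satisfies $N''+N=4f(x\times\tau)>0$. It is therefore smooth and strongly convex. By the Crofton formula, short arcs of great circles minimize length. So the geodesics are the great circles, and each has length $2\int_{S^2}f$. The segment from the mean value of $f$ to $f$ gives the required path.
\end{proof}

\end{document}
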